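# The cardinals can be well-quasi-ordered without the axiom of choice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct models of ZF + ¬AC with no infinite decreasing sequence of cardinals and no infinite antichain of cardinals. Thus neither the well-foundedness of the cardinals nor the ∞-trichotomy principle of Feldman and Orhon implies choice. The models satisfy any prescribed amount of dependent choice, and we determine their injective and surjective cardinal orders completely. The Partition Principle can be made to hold or to fail. This also separates several forms of cardinal well-foundedness introduced by Blass and Kulshreshtha.

## 1. Introduction

Write $|X|\le|Y|$ if $X$ injects into $Y$, and $|X|\le^*|Y|$ if some subset of $Y$ maps onto $X$. The axiom of choice (AC) is equivalent to the cardinals being well-ordered by $\le$. We consider two weakenings.

**Problem A.** Does the well-foundedness of the cardinals imply AC?

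**Problem B.** Does the finiteness of all antichains of cardinals imply AC?

### Previous results

Problem A is a long-standing question [1, 5], and is recorded as open in November 2026 in [4]. Karagila [7] showed that $\mathsf{DC}_\kappa$ does not exclude decreasing sequences of cardinals. Howard and Tachtsis [5] showed that, with atoms, choice for linearly ordered families does not exclude them either.

Blass and Kulshreshtha [2] distinguished several forms $\mathsf{WF}^x_y$ of well-foundedness. Under DC these can be stated as follows. Take any sequence $\mathfrak m_0,\mathfrak m_1,\dots$ that is weakly decreasing for $\le$ (if $x=\mathsf i$) or for $\le^*$ (if $x=\mathsf s$). Then for some $k$ we have $\mathfrak m_k=\mathfrak m_{k+1}$, $\mathfrak m_k\le\mathfrak m_{k+1}$ or $\mathfrak m_k\le^*\mathfrak m_{k+1}$, according as $y=\mathsf b$, $\mathsf i$ or $\mathsf s$. They proved implications among these forms and left open whether any of them implies AC.

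For Problem B, a fixed finite bound on the size of antichains implies AC. This is due to Tarski (see [9, Appendix A]) and was rediscovered by Feldman and Orhon [3], who posed the problem.

The Partition Principle (PP) says that $\le^*$ and $\le$ coincide. OpenAI [10] recently proved that PP does not imply AC. The Weak Partition Principle (WPP) says that $|X|<|Y|\le^*|X|$ never holds.

### New results

Let $\mathsf{AC}_{\mathrm{WO}}$ denote choice for well-ordered families.

**Theorem 1.** *Let $V\models\mathsf{ZFC}$, let $\kappa=\kappa^{<\kappa}$ be uncountable, and let $1\le n<\omega$. There is a symmetric extension $N\models\mathsf{ZF}+\mathsf{AC}_{\mathrm{WO}}+\mathsf{DC}_{<\kappa}+\neg\mathsf{AC}$, with sets $S_1,\dots,S_n$, in which the following hold.*

1. *Every set $X$ is equinumerous with*
$$\mu_0\sqcup(S_1\times\mu_1)\sqcup\dots\sqcup(S_n\times\mu_n)$$
*for a unique sequence $\mu_0\ge\dots\ge\mu_n$ of well-ordered cardinals in which each of $\mu_1,\dots,\mu_n$ is $0$ or at least $\kappa$. Write $\mu_i(X)$ for its terms.*
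2. *$|X|\le|Y|$ if and only if $\mu_i(X)\le\mu_i(Y)$ for all $i\le n$.*
3. *$|X|\le^*|Y|$ if and only if $\mu_i(X)\le\mu_i(Y)$ for $i=0,1$.*

**Corollary 2.** *In each of these models the cardinals are well-founded and have no infinite antichain, under both $\le$ and $\le^*$. Moreover:*

- *If $n=1$, then PP and all the principles $\mathsf{WF}^x_y$ hold.*
- *If $n=2$, then $\mathsf{WF}^{\mathsf s}_{\mathsf i}$ holds, while WPP and $\mathsf{WF}^{\mathsf s}_{\mathsf b}$ fail.*
- *If $n=3$, then $\mathsf{WF}^{\mathsf i}_{\mathsf b}$ and $\mathsf{WF}^{\mathsf s}_{\mathsf s}$ hold, while $\mathsf{WF}^{\mathsf s}_{\mathsf i}$ fails.*

We may take $V=L$ and any uncountable regular $\kappa$. So, assuming only that ZF is consistent, Problems A and B have negative answers, even in the presence of any prescribed $\mathsf{DC}_\lambda$. The two hypotheses together do not even imply WPP.

### Method and credit

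The starting point is Karagila's *absolute representative* [8, §3]; see also Zapletal's cofinal orbits [11]. Its content is that, over a given support, every other support can be moved into one fixed larger support. This preserves $\mathsf{AC}_{\mathrm{WO}}$. We make the idea exact: Lemma 4 prescribes the filter of supports that an object has, after the move, over the larger support. The trivial prescription gives $\mathsf{AC}_{\mathrm{WO}}$, and the others compute all cardinalities.

The closest work is [10]. Its model satisfies $\mathsf{AC}_{\mathrm{WO}}$ and has a set $A$ with two properties: every nonempty set is an image of some $A\times\eta$, and every non-well-orderable image of $A$ is equinumerous with $A$. We point out that this already gives negative answers to Problems A and B. Slicing a set into images of $A$ shows that it has size $|A|\cdot\mu+\lambda$, and pairs of ordinals are well-quasi-ordered. I have not seen this consequence recorded. That argument does not provide higher dependent choice, and it cannot give the separations for $n\ge2$, since PP holds in that model.

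Counting elements by their filters of supports, the rewriting system of Lemma 11, and the generic selection in Lemma 7 all have counterparts in [10], which works with a monoid. Here the ranks allow PP to fail, and a pressing-down argument valid for every $\kappa$ replaces the real-valued heights of [10]. Our proof uses no result of [10]. We assume only standard facts about forcing and symmetric extensions [6, Chapters 14–15].

## 2. The geometry of supports

Fix $\kappa$ and $n$ as in Theorem 1, and note that $\kappa$ is regular. *Small* means of size less than $\kappa$.

In a preorder, $x<y$ means $x\le y$ and $y\not\le x$. Meets and greatest elements are determined up to equivalence. We write ${\downarrow}x$ and ${\uparrow}x$ for the sets of elements below and above $x$. A *filter* is a nonempty upward closed set that is closed under binary meets. A *base* of a filter is a subset whose upward closure is the filter. For a group action, $G_u$ is the stabilizer of $u$.

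**Proposition 3.** *There are a preorder $U$ of size $\kappa$ with binary meets, a function $\operatorname{rk}:U\to\{1,\dots,n\}$, and a group $G$ acting on $U$ and preserving order and rank, with the following properties.*

**(G1)** *Every small subset of $U$ has an upper bound, and $G_u$ fixes ${\downarrow}u$ pointwise.*

**(G2)** *For each $u$ and $1\le i\le n$ there is a greatest element $u^{(i)}\le u$ of rank at most $i$. For a filter $F$, let $\operatorname{rk}F$ be the least $i$ such that $u^{(i)}\in F$ for all $u\in F$. For all $u$ and $i$ there is $v>u$ with $\operatorname{rk}v=\operatorname{rk}({\uparrow}v)=i$.*

**(G3)** *Every filter has a small base, and this remains true in every forcing extension in which $\kappa$ is regular. For each filter $F$, the group $G_F=\bigcup_{u\in F}G_u$ has small index in $\{g:gF=F\}$.*

**(G4)** *Let $a<a'$ and $a<b$, let $F\subseteq{\uparrow}a'$ be a filter of rank $i$, and let $Z\subseteq U$ be small. Suppose $i=1$ or $b^{(i-1)}\le a$. Then there is $g\in G_a$ such that*

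- *$gb$ is a lower bound of $F$;*
- *$z\wedge gb\le a$ for every $z\in{\uparrow}a'\setminus F$;*
- *$Z\cap{\downarrow}gb\subseteq{\downarrow}a$.*

**(G5)** *Let $a,b\le e$ and $g\in G_{a\wedge b}$. There are $t\ge e,ge$ and $g_0=1,g_1,g_2,g_3,g_4=g$ in $G$ with*
$$g_0a=g_1a,\qquad g_1b=g_2b,\qquad g_2a=g_3a,\qquad g_3b=g_4b,$$
*such that for all $x,y\le e$ and $k,l\le4$:*

- *if $g_kx\le t$, then $g_kx\in\{x,gx\}$;*
- *if $g_kx=g_ly\not\le t$, then $x=y$.*

We prove this in Section 5. First we derive Theorem 1 from it.

By (G1), $G_F$ is a directed union of groups and fixes $F$ setwise. By (G2) and (G3) there are exactly $\kappa$ filters. If $E$ is a filter, so is $E\cap{\uparrow}a$. If $\operatorname{rk}a=1$, then $z\ge a$ implies $z^{(i)}\ge a$, so
$$\operatorname{rk}(E\cap{\uparrow}a)\le\operatorname{rk}E.\tag{1}$$

Say that $g$ *moves $b$ off $Z$ over $a$* if $g\in G_a$ and $Z\cap{\downarrow}gb\subseteq{\downarrow}a$. Such a $g$ exists whenever $a\le b$ and $Z$ is small. This is trivial if $b\le a$. Otherwise apply (G4) with $a'>a$ of rank $1$ and $F={\uparrow}a'$. For any such $g$,
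$$\text{if $Z$ contains a base of a filter $E'$ with $a\notin E'$, then $gb\notin E'$.}\tag{2}$$

The next lemma is our exact form of the absolute representative.

**Lemma 4.** *Let $a<a'$ both have rank $1$. Let $E\subsetneq{\uparrow}a$ and $F\subseteq{\uparrow}a'$ be filters with $\operatorname{rk}F\le\operatorname{rk}E$. There is $b\in E$ such that, for every small $Z$, some $g$ moves $b$ off $Z$ over $a$ and satisfies $gE\cap{\uparrow}a'=F$.*

*Proof.* Let $i=\operatorname{rk}F$. If $i=1$, take any $b\in E$ and put $d=a$. If $i>1$, take $b\in E$ with $d=b^{(i-1)}\notin E$. In both cases $a\le d<b$ and $d\notin E$.

Given $Z$, there is $g_1$ moving $d$ off $Z$ over $a$ with $g_1d<a'$. If $d\le a$, take $g_1=1$. Otherwise apply (G4) to $a,a',d,{\uparrow}a',Z\cup\{a'\}$.

Now apply (G4) to $g_1d,a',g_1b,F,Z$, obtaining $g_2\in G_{g_1d}\subseteq G_a$. Then $g=g_2g_1$ moves $b$ off $Z$ over $a$. Since $gb\in gE$ is a lower bound of $F$, we have $F\subseteq gE$. If $z\in{\uparrow}a'\setminus F$, then $z\wedge gb\le g_1d=gd\notin gE$, so $z\notin gE$. ∎

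## 3. The symmetric extension

Let $\mathbb P$ consist of the small partial functions $U\times\kappa\to2$, ordered by reverse inclusion. It has size $\kappa$ and is $\kappa$-closed. So it preserves cardinals and cofinalities and adds no small sequences of ground-model elements.

Let $G$ act by $(gp)(gu,\xi)=p(u,\xi)$. The groups $G_u$ form a base for a normal filter of subgroups. Let $\mathsf{HS}$ be the class of hereditarily symmetric names, and let $\mathsf{HS}_u$ consist of those fixed by $G_u$. For generic $H$ put
$$N=\{\dot x^H:\dot x\in\mathsf{HS}\},\qquad N_u=\{\dot x^H:\dot x\in\mathsf{HS}_u\}.$$
Then $N=\bigcup_uN_u$ is a model of ZF. Each $N_u$ contains $V$ and everything definable in $N$ from members of $N_u$.

By closure and (G1), every small sequence in $V[H]$ of members of $N$ has a sequence of names in $V$, all lying in one $\mathsf{HS}_u$. So the sequence belongs to $N$. Hence $N\models\mathsf{DC}_{<\kappa}$.

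Let $\operatorname{supp}p$ be the projection of $\operatorname{dom}p$ to $U$. Let $p{\restriction}a$ be the restriction of $p$ to ${\downarrow}a\times\kappa$. For $g\in G_a$ we have $(gp){\restriction}a=p{\restriction}a$, which gives:

**(∗)** If $\operatorname{supp}p\subseteq{\downarrow}b$, $q\le p{\restriction}a$, and $g$ moves $b$ off $\operatorname{supp}q$ over $a$, then $gp$ is compatible with $q$.

**Lemma 5.** *Suppose the set of conditions forcing $\varphi$ is $G_a$-invariant. If $p\Vdash\varphi$, then $p{\restriction}a\Vdash\varphi$.*

*Proof.* Choose $b$ above $a$ and $\operatorname{supp}p$. By (∗), every $q\le p{\restriction}a$ is compatible with some $gp$ with $g\in G_a$, and $gp\Vdash\varphi$. ∎

In $V[H]$ define, for $x\in N$,
$$\sigma(x)=\{u:x\in N_u\},\qquad\sigma_a(x)=\sigma(x)\cap{\uparrow}a.$$
Since $(g\dot x)^{gH}=\dot x^H$, computing $\sigma(x)$ from $gH$ in place of $H$ gives $g\sigma(x)$. In particular, for $g\in G_a$,
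$$p\Vdash\sigma_a(\dot x)=E\quad\Longrightarrow\quad gp\Vdash\sigma_a(g\dot x)=gE.\tag{3}$$

**Lemma 6.** *For $x\in N$, the set $\sigma(x)$ is a filter and belongs to $V$. If $F\subseteq\sigma(x)$ is a filter, then $x$ has a name in $\mathsf{HS}$ fixed by $G_F$.*

*Proof.* We start with a mixing observation. Let $K$ be a subgroup containing some $G_u$, let $\dot x\in\mathsf{HS}$, and let $p\in H$. Suppose that $p\cup gp\Vdash\dot x=g\dot x$ whenever $g\in K$ and $gp$ is compatible with $p$. Put
$$\dot x'=\{(r,\dot y):\exists q\,((q,\dot y)\in\dot x\text{ and }r\le p,q)\}.$$
The name $\bigcup_{g\in K}g\dot x'$ is in $\mathsf{HS}$ and is fixed by $K$. Its value is $\bigcup\{(g\dot x)^H:g\in K,\ gp\in H\}=\dot x^H$.

Clearly $\sigma(x)$ is nonempty and upward closed. Let $\dot x\in\mathsf{HS}_a$ and $\dot y\in\mathsf{HS}_b$ name $x$, and let $p\in H$ force $\dot x=\dot y$. Take $e$ above $a$, $b$ and $\operatorname{supp}p$. Suppose $g\in G_{a\wedge b}$ and $gp$ is compatible with $p$, and apply (G5). Its last two clauses show that $q=\bigcup_{k\le4}g_kp$ is a condition with $q{\restriction}t=p\cup gp$. This condition forces
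$$\dot x=g_1\dot x=g_1\dot y=g_2\dot y=g_2\dot x=g_3\dot x=g_3\dot y=g\dot y=g\dot x.$$
Both $\dot x$ and $g\dot x$ lie in $\mathsf{HS}_t$, so $p\cup gp\Vdash\dot x=g\dot x$ by Lemma 5. The observation gives $a\wedge b\in\sigma(x)$.

Thus $\sigma(x)$ is a filter. By (G3), every filter in $V[H]$ has a small base, so it lies in $V$.

Finally, let $Z$ be a small base of $F$. There are a sequence $\langle\dot x_z:z\in Z\rangle\in V$ with $\dot x_z\in\mathsf{HS}_z$, and a condition $p\in H$ forcing all these names equal to $\dot x$. Every $g\in G_F$ fixes some $\dot x_z$. So the observation applies with $K=G_F$. ∎

Let $c_u\subseteq\kappa$ be the generic set added at coordinate $u$. These sets are distinct. For a filter $F$ put $\bar F=\{c_u:u\in F\}$. Its canonical name is fixed by $G_F$, so $F\subseteq\sigma(\bar F)$. In fact
$$\sigma(\bar F)=F.\tag{4}$$
To see this, suppose $a\notin F$ and $p$ forces $\bar F$ to equal a given name in $\mathsf{HS}_a$. Take $b\in F$ above $a$ and $\operatorname{supp}p$. Let $g$ move $b$, over $a$, off the union of $\operatorname{supp}p$ and a small base of $F$. Then $p\cup gp$ is a condition forcing $\bar F=\overline{gF}$. So $gb\in gF=F$, contrary to (2).

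**Lemma 7.** *For $X\in N_a$ there is in $N$ an injection on $X$ of the form $x\mapsto(\overline{\sigma_a(x)},\rho(x))$, where $\rho(x)$ is an ordinal.*

*Proof.* In $V$, choose a representative $F_0$ of each $G$-orbit of filters, together with a small base $Z_0$ of it. A *frame* of a filter $F$ in this orbit is a coset $gG_{F_0}$ with $gF_0=F$. By (G3), the set of frames of $F$ is small.

For $\xi<\kappa$, the *$\xi$-pattern* of the frame $gG_{F_0}$ is the equivalence class of
$$\langle c_{gz}\cap\xi:z\in Z_0\rangle,$$
where two sequences are equivalent if they agree on $Z_0\cap{\downarrow}z$ for some $z\in Z_0$. The pattern depends only on the coset. By closure it lies in $V$. Fix in $V$ a well-ordering of all possible patterns.

If $g$ and $g'$ represent different frames of $F$, then $gz\ne g'z$ for all $z\in Z_0$. So their $\xi$-patterns differ for all sufficiently large $\xi<\kappa$. By regularity there is a least $\xi$ at which all frames of $F$ have different patterns. Let $\phi^H(F)$ be the frame whose pattern at this $\xi$ is least. Since $c^{hH}_{hu}=c^H_u$, we have
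$$\phi^{hH}(hF)=h\phi^H(F)\qquad(h\in G).\tag{5}$$

Take a name $\dot X\in\mathsf{HS}_a$ for $X$. In $V$, enumerate as $\langle\dot y_\eta\rangle$ the members of $\mathsf{HS}$ of name rank below a sufficiently large $\theta$. For $x\in X$, let $F=\sigma_a(x)$ and $\phi^H(F)=gG_{F_0}$. Let $\rho(x)$ be the least $\eta$ such that $G_{F_0}$ fixes $\dot y_\eta$ and $(g\dot y_\eta)^H=x$. By Lemma 6 we can choose $\theta$ so that such an $\eta$ is forced to exist for every $x$. The value $\rho(x)$ does not depend on the representative $g$, and $F$ and $\rho(x)$ together determine $x$.

Let $\dot R$ name the resulting injection. By (5), replacing any generic $H$ by $hH$ with $h\in G_a$ leaves this injection unchanged. Hence the set of pairs $(p,\dot y)$ with $p\Vdash\dot y\in\dot R$, where $\dot y\in\mathsf{HS}$ has rank below a sufficiently large bound, is a name for it in $\mathsf{HS}_a$. ∎

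Call the sets $\{x\in X:\sigma_a(x)=F\}$ the *$a$-fibres* of $X$. Lemma 7 well-orders them uniformly in $N$. Also, $V$ supplies a sequence of bijections between the ordinals below any bound and their cardinalities. We conclude:

**(∗∗)** Let $X,Y\in N_a$. If each $a$-fibre of $X$ is no larger in $V[H]$ than the corresponding $a$-fibre of $Y$, then $X$ injects into $Y$ in $N$.

## 4. The cardinals of $N$

Let $X\in N_a$, where $\operatorname{rk}a=1$. For $1\le i\le n$ put
$$X_a^i=\{x\in X\setminus N_a:\operatorname{rk}\sigma_a(x)\ge i\}.$$
Define $\mu_0(X)=|X|^{V[H]}$ and $\mu_i(X)=|X_a^i|^{V[H]}$. We will see that these do not depend on $a$.

**Lemma 8.** *Let $a'>a$ have rank $1$. In $V[H]$, the $a'$-fibre of $X$ over ${\uparrow}a'$ has size $\mu_0(X)$. The $a'$-fibre over any filter $F\subsetneq{\uparrow}a'$ of rank $i$ has size $\mu_i(X)$. For $i\ge1$, the cardinal $\mu_i(X)$ is $0$ or at least $\kappa$.*

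*Proof.* Let $F\subseteq{\uparrow}a'$ be a filter of rank $i$, allowing $F={\uparrow}a'$. Put $\mu=\mu_i(X)$ and
$$Y=\{x\in X\setminus N_a:\sigma_{a'}(x)=F\}.$$
By (1), $Y\subseteq X_a^i$. We show that $|Y|\ge\kappa\cdot\mu$ if $\mu>0$. This proves the lemma, because every rank occurs by (G2), and the fibre over ${\uparrow}a'$ is the corresponding $Y$ together with $X\cap N_a$.

For each filter $E\subsetneq{\uparrow}a$ of rank at least $i$, fix in $V$ an element $b_E$ given by Lemma 4. Fix a name $\dot X\in\mathsf{HS}_a$ for $X$. In $V[H]$, enumerate $X_a^i$ injectively as $\langle x_\xi:\xi<\mu\rangle$. Put $E_\xi=\sigma_a(x_\xi)$, and choose a name $\dot x_\xi\in\mathsf{HS}_{b_{E_\xi}}$ for $x_\xi$. Take a name for the function $\xi\mapsto(E_\xi,\dot x_\xi)$ and a condition $p_0\in H$ forcing these properties.

For $p\in H$ below $p_0$ and a filter $E$, let $I_{p,E}$ be the set of $\xi$ for which $p$ decides this pair, with first coordinate $E$. These sets cover $\mu$, and there are at most $\kappa$ of them. So it suffices to show that $|Y|\ge\kappa\cdot|I|$ for each nonempty $I=I_{p,E}$.

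The sequence $\langle\dot x_\xi:\xi\in I\rangle$ is in $V$. The condition $p$ forces that its terms are distinct members of $\dot X$ with $\sigma_a(\dot x_\xi)=E$. Let $b=b_E$. The group $G_b$ fixes $a$, $E$ and all these names. By (3) and Lemma 5, $p'=p{\restriction}b$ forces the same statement.

Let $Z\subseteq U$ be small; then $Z\in V$. Consider those $g$ that move $b$ off $Z$ over $a$ and satisfy $gE\cap{\uparrow}a'=F$. The corresponding conditions $gp'$ are predense below $p'{\restriction}a$: given $q\le p'{\restriction}a$, apply Lemma 4 to $Z\cup\operatorname{supp}q$ and use (∗). Hence $gp'\in H$ for one such $g$.

By (3), the elements $(g\dot x_\xi)^H$ for $\xi\in I$ are distinct members of $X$ whose $\sigma_a$-value is $gE$. They lie in $Y$, since $a\notin gE$ and $gE\cap{\uparrow}a'=F$.

Repeat this $\kappa$ times in $V[H]$. At each step let $Z$ contain small bases of all the filters $g'E$ obtained earlier. By (2), the resulting filters are distinct. So $Y$ contains $\kappa$ disjoint sets of size $|I|$. ∎

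By (1), $X^i_{a'}\subseteq X^i_a$. By (G2) and Lemma 8, $X^i_{a'}$ contains a fibre of size $|X^i_a|$. So $a$ and $a'$ give the same invariants. Any two choices of $a$ have a common strict upper bound of rank $1$, so the invariants depend only on $X$.

### Proof of Theorem 1

*Injections.* Suppose $f:X\to Y$ is an injection in $N$. Choose $a$ of rank $1$ with $f,X,Y\in N_a$. Then $\sigma_a(f(x))=\sigma_a(x)$ for all $x\in X$, so $\mu_i(X)\le\mu_i(Y)$ for all $i$. The converse follows from Lemma 8 and (∗∗), applied at $a'$. By the Cantor–Bernstein theorem, two sets are equinumerous in $N$ exactly when their invariants agree.

*Normal forms.* Put
$$S_k=\{\bar F:F\text{ is a filter and }\operatorname{rk}F\le k\}.$$
This set has a $G$-invariant name and has size $\kappa$ in $V[H]$. By (4), (1), (G2) and Lemma 8, we have $\mu_i(S_k)=\kappa$ for $i\le k$ and $\mu_i(S_k)=0$ for $i>k$.

Pairing an element with an ordinal does not change $\sigma$. So the set displayed in part 1 has invariants exactly $\mu_0,\dots,\mu_n$. By Lemma 8, the invariants of any set form a sequence of the permitted kind. This proves parts 1 and 2. It also shows that the invariants are definable in $N$ from $S_1,\dots,S_n$. Ordinals have $\mu_1=0$, so $S_1$ cannot be well-ordered in $N$.

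*Surjections.* Suppose $f$ maps a subset of $Y$ onto $X$, where $f,X,Y\in N_a$ and $\operatorname{rk}a=1$. Since $f$ sends members of $N_a$ into $N_a$, we have $X\setminus N_a\subseteq f[Y\setminus N_a]$. So $\mu_i(X)\le\mu_i(Y)$ for $i=0,1$.

For the converse we first show $|S_n|\le^*|S_1|$. Let $W=\{c_u:\operatorname{rk}u=1\}$. For each filter $F$ and each $u\in F$ of rank $1$, the set
$$\{(c_{gu},\overline{gF}):g\in G\}$$
is a partial function on $W$ with a $G$-invariant name. Enumerating the pairs $(u,F)$ in $V$ gives $|S_n|\le^*|W\times\kappa|$ in $N$. Taking $F={\uparrow}u$ and using (4) shows that $\sigma(c_u)={\uparrow}u$. Thus $\mu_0(W\times\kappa)=\kappa$, and $\mu_i(W\times\kappa)=0$ for $i\ge2$. By part 2, $|W\times\kappa|\le|S_1|$.

Now if $\mu_i(X)\le\mu_i(Y)$ for $i=0,1$, then
$$|X|\le\mu_0(Y)+|S_n|\cdot\mu_1(Y)\le^*\mu_0(Y)+|S_1|\cdot\mu_1(Y)\le|Y|.$$
This proves part 3.

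*Well-ordered choice.* Let $\langle X_\xi:\xi<\eta\rangle\in N_a$ be a sequence of nonempty sets, where $a<a'$ have rank $1$. By Lemma 8, each $X_\xi$ meets $N_{a'}$. By Lemma 7, the set $N_{a'}\cap\bigcup_\xi X_\xi$ belongs to $N$ and is well-orderable there. This gives a choice function. We proved $\mathsf{DC}_{<\kappa}$ in Section 3. ∎

### Proof of Corollary 2

Work in $N$. The cardinals embed in $\mathrm{Ord}^{n+1}$ with the product order, which is well-founded. In particular, every set of cardinals is well-orderable. Every infinite sequence of tuples has a subsequence that is weakly increasing in each coordinate, so antichains are finite. The same argument with the first two coordinates applies to $\le^*$. Thus $\mathsf{WF}^{\mathsf i}_{\mathsf b}$ and $\mathsf{WF}^{\mathsf s}_{\mathsf s}$ hold for every $n$.

If $n=1$, the two orders coincide. So PP and all the principles $\mathsf{WF}^x_y$ hold.

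If $n=2$, then $|S_1|<|S_2|\le^*|S_1|$, so WPP fails. Alternating these two cardinals refutes $\mathsf{WF}^{\mathsf s}_{\mathsf b}$. Along any weakly $\le^*$-decreasing sequence, $(\mu_0,\mu_1)$ is eventually constant. After that, $\mu_2$ cannot strictly decrease at every step. So $\mathsf{WF}^{\mathsf s}_{\mathsf i}$ holds.

If $n=3$, consider the cardinals with invariants $(\kappa^+,\kappa^+,\kappa^+,0)$ and $(\kappa^+,\kappa^+,\kappa,\kappa)$. They are $\le^*$-equivalent and $\le$-incomparable. Alternating them refutes $\mathsf{WF}^{\mathsf s}_{\mathsf i}$. ∎

## 5. Proof of Proposition 3

We work in $V$. We build a category whose objects are the types of supports and whose arrows are the ways one support can lie below another.

### 5.1. Tame extensions

Call a set-sized category $\mathcal C$ *admissible* if all its arrows are monic and it has pullbacks. Let $\mathcal C/X$ be the set of arrows into $X$, preordered by putting $x\le y$ if $x=yz$ for some $z$. When all arrows are monic, pullbacks are exactly the meets in these preorders. Composition with $y:Y\to X$ is an isomorphism of $\mathcal C/Y$ onto ${\downarrow}y$.

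For an inclusion $\mathcal C\subseteq\mathcal D$ of admissible categories, call the objects and arrows of $\mathcal C$ *old* and the others *new*. The inclusion is *tame* if the following hold.

**(T1)** If a composite $yz$ is old, then $z$ is old.

**(T2)** Meets in $\mathcal C$ remain meets in $\mathcal D$.

**(T3)** For every new arrow $z$ into an old object $X$ there are $r,s\in\mathcal C/X$ with $r<z$ and $r<s$, such that every old arrow below $z$ is below $r$, and
$$\text{for all }x\in\mathcal C/X,\qquad s\le x\quad\text{or}\quad x\wedge z\le r.$$

**Lemma 9.** *Let $\langle\mathcal C_\alpha:\alpha\le\delta\rangle$ be a continuous chain, starting with an admissible category, whose successor steps are tame.*

1. *All its terms are admissible, their orders and meets agree, and (T3) holds for $\mathcal C_\alpha\subseteq\mathcal C_\beta$ whenever $\alpha<\beta$.*
2. *Suppose $\delta=\kappa$ and all earlier terms are small. Then every filter in $\mathcal C_\kappa/X$ has a small base. This remains true in every forcing extension in which $\kappa$ is regular.*

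*Proof.* (1) Agreement of orders and meets follows by induction from (T1) and (T2). It gives admissibility at limits.

Fix $\alpha$ and prove (T3) by induction on $\beta$. Limit stages are immediate. Suppose $z\in\mathcal C_{\beta+1}\setminus\mathcal C_\beta$ has codomain in $\mathcal C_\alpha$, and let $(r_1,s_1)$ be its pair over $\mathcal C_\beta$. Let $x$ range over arrows of $\mathcal C_\alpha$ with the same codomain. There are three cases.

- If $r_1,s_1\in\mathcal C_\alpha$, use this pair.
- If $r_1\notin\mathcal C_\alpha$, use the pair $(r,s)$ of $r_1$ over $\mathcal C_\alpha$. If $s\not\le x$, then $x\wedge r_1\le r<r_1$. So $r_1\not\le x$, and therefore $s_1\not\le x$. Hence $x\wedge z\le x\wedge r_1\le r$.
- If $r_1\in\mathcal C_\alpha$ and $s_1\notin\mathcal C_\alpha$, let $(r,s)$ be the pair of $s_1$ over $\mathcal C_\alpha$, and use $(r_1,s)$. We have $r_1\le r<s$. If $s\not\le x$, then $s_1\not\le x$ as before, so $x\wedge z\le r_1$.

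(2) Work in any extension in which $\kappa$ is regular, and suppose $F$ has no small base. For each sufficiently large limit $\alpha<\kappa$, choose $z_\alpha\in F$ above no member of $F\cap\mathcal C_\alpha$. Let $(r_\alpha,s_\alpha)$ be its pair over $\mathcal C_\alpha$. Then $r_\alpha\notin F$. For $x\in F\cap\mathcal C_\alpha$ we have $x\wedge z_\alpha\in F$, so (T3) gives $s_\alpha\le x$.

By Fodor's lemma and smallness of the stages, $s_\alpha$ has a constant value $s$ for unboundedly many $\alpha$. Then $s$ is a lower bound of $F$. For such an $\alpha$ we get $s\le z_\alpha$, hence $s\le r_\alpha$. This contradicts $r_\alpha<s_\alpha$. ∎

A *ranked category* is an admissible category whose objects have ranks in $\{1,\dots,n\}$, subject to the following requirement. Give each arrow the rank of its domain. Then for each arrow $x$ and each $i$ there must be a greatest arrow $x^{(i)}\le x$ of rank at most $i$. We call these arrows *cores*. Since $x^{(i)}=x\,1_{\operatorname{dom}x}^{(i)}$, existence and preservation of cores need only be checked for identities.

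### 5.2. Structures, cones and gluing

A presheaf on $\mathcal C$ is a set $P$ whose elements have objects as *sorts*, with an associative and unital right action: if $p$ has sort $X$ and $f:Y\to X$, then $pf$ has sort $Y$. Put $q\le p$ if $q=pf$ for some $f$.

Call a nonempty presheaf a *structure* if it has binary meets and $pf=pf'$ implies $f=f'$. Each $\mathcal C/X$ is a structure. In any structure, ${\downarrow}p\cong\mathcal C/X$ when $p$ has sort $X$.

**Lemma 10.** *Let $P$ be a structure over an admissible category $\mathcal C$.*

1. *(Cone.) Let a group $\Gamma$ act on $P$ by automorphisms. There is a tame extension with one new object $T$, whose arrows into $T$ are the elements of $P$ together with $\operatorname{Hom}(T,T)=\Gamma$. It has no new arrows into old objects.*
2. *(Gluing.) Let $Q$ be a structure meeting $P$ in a common subpresheaf $D$. Suppose $D\cap{\downarrow}p$ has a greatest element for every $p\in P$. Then $P\cup Q$ is a structure. This applies in particular when $D={\downarrow}d$.*
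3. *(Automorphisms.) Let $(u_\tau,v_\tau)_{\tau\in\Sigma}$ be pairs of elements of $P$, with $u_\tau$ and $v_\tau$ of the same sort. There is a structure $P^*\supseteq P$ on which the free group on $\Sigma$ acts by automorphisms, with $\tau u_\tau=v_\tau$. It is small if $P$ and $\Sigma$ are small.*

*Proof.* (1) Regard an element of sort $X$ as an arrow $X\to T$, and compose using the two actions. All arrows are monic. The preorder of arrows into $T$ is $P$ with a class of equivalent greatest elements added, so it has meets. Tameness is immediate.

(2) For $p\in P$ and $q\in Q$, let $d$ be greatest in $D\cap{\downarrow}p$. The meet of $d$ and $q$ in $Q$ is a meet of $p$ and $q$.

(3) Take a copy $wP$ of $P$ for each element $w$ of the free group. Along each edge $\{w,w\tau\}$ of the Cayley tree, identify $(w\tau)(u_\tau f)$ with $w(v_\tau f)$ for all $f$. Attach the copies one at a time, in order of word length. Each copy is glued along a principal down-set, so by (2) the union is a structure. The group acts by left translation. ∎

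### 5.3. Inserting a support

**Lemma 11.** *Let $\mathcal C$ be a small ranked category. Let $F$ be a filter in $\mathcal C/C$ with lower bounds $a<a'$, where $a:A\to C$. Let $b:A\to B$ be non-invertible. Suppose $F$ has a base of arrows of rank at most $i$, and either $i=1$ or $1_B^{(i-1)}\le b$.*

*Then there is a small tame extension $\mathcal D$, with the same objects and preserving cores, containing an arrow $j:B\to C$ such that:*

1. *$jb=a$, and $j$ is a lower bound of $F$;*
2. *every old arrow below $j$ is below $a$;*
3. *if $z\in\mathcal D/C$ is above $a'$ but above no member of $F$, then $z\wedge j\le a$.*

*Proof.* **Germs.** Consider pairs $(c,f)$ with $c\in F$ and $f:\operatorname{dom}c\to X$. For $d=ch\le c$, the restriction of this pair to $d$ is $fh$. Identify two pairs if they have the same restriction to some member of $F$. Call the equivalence classes *germs into $X$*.

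A germ $\gamma$ has well-defined restrictions $\gamma_0$ to $a$ and $\gamma_1$ to $a'$. These are old arrows, and $\gamma_0<\gamma_1$ because all arrows are monic.

A *letter* is an old arrow or a germ. A germ into $X$ is assigned domain $B$ and codomain $X$. Old arrows act injectively on letters by left composition. For a letter $u$ and an old arrow $x$, write $u\le x$ if $u=xu'$ for some letter $u'$. For a germ, this means that some representative $(c,f)$ has $f\le x$. Passing to a common restriction shows that $u\le x$ and $u\le y$ imply $u\le x\wedge y$. Also,
$$\gamma\le x\ \Longrightarrow\ \gamma_1\le x;\qquad\text{in particular, }\gamma\not\le\gamma_0.\tag{6}$$

**The category.** Define a partial operation on composable letters by
$$f*u=fu\quad(f\text{ old}),\qquad\gamma*(bu)=\gamma_0u.$$
A *word* is a composable string of letters whose last letter is an old arrow. A reduction replaces two adjacent letters $v,u$ by $v*u$, when this is defined. Reductions shorten words.

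For old $f$ we have $(fw)*u=f(w*u)$, with either side defined exactly when the other is. So two overlapping reductions of $f,w,u$ lead to the same result. The only other overlap is in a string $\gamma,bw,u$, and there both reductions lead to $\gamma_0(w*u)$. Disjoint reductions commute. By Newman's lemma, every word has a unique normal form.

The normal forms are the words $\gamma^1\cdots\gamma^m f$, with $m\ge0$, in which no letter after the first is $\le b$. Let these be the arrows of $\mathcal D$, composed by concatenation and reduction. This is a small category containing $\mathcal C$ as the words of length one.

Multiplying a normal word $uw$ on the left by a letter $v$ gives the normal word $(v*u)w$ if $v*u$ is defined, and $vuw$ otherwise. So left multiplication never decreases length, which proves (T1).

Left multiplication by an old arrow is injective. Left multiplication by $\gamma$ is injective in each of the two cases separately. In the first case the result begins with a letter $\le\gamma_0$, and in the second it begins with $\gamma$. By (6) these results differ. Hence every arrow is monic. The same description gives:

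**(A)** For old $x$, a normal word is $\le x$ exactly when its first letter is.

**Meets.** We show, by induction on the sum of their lengths, that arrows $x,y$ with the same codomain have a meet no longer than the longer of them. If both are old, their old meet works by (A). This also proves (T2).

Otherwise assume $y=\gamma y'$ in normal form. By induction $y'\wedge b$ exists. Put $y^-=\gamma\cdot(y'\wedge b)$, reduced. Then:

**(B)** The arrow $y^-$ is shorter than $y$, and $y^-\le y$ and $y^-\le\gamma_0$. Every $w\le y$ that does not begin with $\gamma$ satisfies $w\le y^-$.

Indeed, multiplying a word below $b$ by $\gamma$ preserves its length and gives a word below $\gamma_0$. Any $w\le y$ has the form $\gamma\cdot w'$ with $w'\le y'$, and it begins with $\gamma$ unless $w'\le b$. From (B) we get:

**(C)** If no $w\le x$ begins with $\gamma$, then $x\wedge y^-$ is a meet of $x$ and $y$.

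There are three cases.

- Suppose $x$ is old. If $\gamma\le x$, then $y\le x$. Otherwise (A) and (C) apply.
- Suppose $x=\gamma x'$. Then $\gamma\cdot(x'\wedge y')$ is a meet, since multiplication by $\gamma$ is injective.
- Suppose $x=\delta x'$ with $\delta\ne\gamma$. We cannot have both $\gamma\le\delta_0$ and $\delta\le\gamma_0$, since (6) would give $\gamma_0<\delta_0<\gamma_0$. By symmetry assume $\gamma\not\le\delta_0$. By (A), and (B) for $x$, no $w\le x$ begins with $\gamma$. So (C) applies.

Thus $\mathcal D$ is admissible.

**Property (T3).** We use induction on the length of a new arrow $y=\gamma y'$. By (B), old arrows below $y$ are below $y^-$. By (A) and (6), $y^-<y$. For old $x$, either $\gamma\le x$, in which case $y\le x$ and $\gamma_1\le x$, or else $x\wedge y\le y^-$.

If $y^-$ is old, the pair $(y^-,\gamma_1)$ therefore works. Otherwise use the pair $(r,s)$ of $y^-$. If $s\not\le x$, then $x\wedge y^-\le r<y^-$, so $y\not\le x$. Hence $x\wedge y\le x\wedge y^-\le r$.

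**Cores.** Let $y=\gamma y'$ be a new arrow into $X$ of rank at most $k$. If $k<i$, its last letter is an old arrow below $1_B^{(i-1)}\le b$, contrary to normality. So $k\ge i$. The germ $\gamma$ has a representative $(c,f)$ of rank at most $i$. Thus $\gamma\le1_X^{(k)}$, and $y\le1_X^{(k)}$ by (A). So cores are preserved.

**The arrow $j$.** Let $\iota$ be the germ of the pairs $(c,c)$ with $c\in F$. Then $\iota_0=a$. For old $x$, we have $\iota\le x$ exactly when $x\in F$. Put $j=\iota1_B$, which is normal because $b$ is non-invertible. Then $jb=a$, and $j^-$ is equivalent to $a$. Statements 1 and 2 follow from (A) and (B).

We prove statement 3 by induction on the length of $z$. If $z$ is old, then $\iota\not\le z$, so $z\wedge j\le j^-\le a$. If $z=\delta z'$, then $a<a'\le z^-\le\delta_0$ by (B). So $\delta\ne\iota$, and $\delta\not\le a$ by (6). Hence no arrow below $j$ begins with $\delta$. By (C), $z\wedge j$ is equivalent to $z^-\wedge j$, and the induction hypothesis applies to $z^-$. ∎

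### 5.4. The recursion

For $\alpha<\kappa$ we construct a small ranked category $\mathcal C_\alpha$, a small structure $U_\alpha$ over it, and a small set $\Sigma_\alpha$. The free group $\Gamma_\alpha$ on $\Sigma_\alpha$ will act on $U_\alpha$ by automorphisms. All these objects and actions increase with $\alpha$, and we take unions at limits. Start with one object of rank $1$, one arrow, a one-point structure, and $\Sigma_0=\varnothing$.

There are two kinds of task.

- An *insertion task* consists of data for Lemma 11, with $F$ specified by a small base of arrows of rank at most $i$.
- A *zigzag task* consists of $e,e'\in U_\alpha$ of the same sort and arrows $\hat a,\hat b$ into that sort, such that $e\hat c=e'\hat c$ for $\hat c=\hat a\wedge\hat b$.

Orders, meets and cores will be preserved, so tasks remain valid at later stages. Each stage has at most $\kappa$ tasks. By standard bookkeeping, we schedule every task that appears at unboundedly many later stages. Stage $\alpha$ has four steps.

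**Step 1.** Apply Lemma 10(1) $n$ times, always with the group $\Gamma_\alpha$. First add a cone $T^1$ over $U_\alpha$. Then add a cone $T^{k+1}$ over the structure of arrows into $T^k$, for $1\le k<n$. Give $T^k$ rank $k$, and regard its identity as an element $t^k_\alpha$ of the subsequent structures.

We have $t^1_\alpha<\dots<t^n_\alpha$, and all of these are strictly above $U_\alpha$. Old cores are unchanged, and $(t^k_\alpha)^{(i)}=t^{\min(i,k)}_\alpha$. Put $t=t^n_\alpha$.

**Step 2.** If an insertion task is scheduled, apply Lemma 11. In either case call the resulting category $\mathcal C_{\alpha+1}$. Put $P=\mathcal C_{\alpha+1}/T^n={\downarrow}t$, so that $P\supseteq U_\alpha$.

**Step 3.** If a zigzag task is scheduled, take three new copies ${\downarrow}e_1,{\downarrow}e_2,{\downarrow}e_3$ of ${\downarrow}e$. Glue the first and third to $P$ along principal down-sets, by setting
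$$e_1\hat a=e\hat a,\qquad e_3\hat b=e'\hat b.$$
Then glue the second by setting
$$e_2\hat b=e_1\hat b,\qquad e_2\hat a=e_3\hat a.$$

We check that the last gluing is allowed. Its two prescriptions agree on ${\downarrow}\hat c$. Together they define an injection on ${\downarrow}\hat a\cup{\downarrow}\hat b$, because the three pieces ${\downarrow}\hat c$, ${\downarrow}\hat b\setminus{\downarrow}\hat c$ and ${\downarrow}\hat a\setminus{\downarrow}\hat c$ go into the disjoint sets $P$, ${\downarrow}e_1\setminus P$ and ${\downarrow}e_3\setminus P$. The image meets $P$, ${\downarrow}e_1$ and ${\downarrow}e_3$ in the principal down-sets of $e\hat c$, $e_1\hat b$ and $e_3\hat a$. So Lemma 10(2) applies. In the enlarged structure,
$$\begin{gathered}
e_1\wedge t=e_1\hat a,\qquad e_2\wedge t=e_2\hat c=e\hat c,\qquad e_3\wedge t=e_3\hat b,\\
e_1\wedge e_2=e_1\hat b,\qquad e_2\wedge e_3=e_2\hat a,\qquad e_1\wedge e_3\le t.
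\end{gathered}\tag{7}$$

**Step 4.** Apply Lemma 10(3) to the current structure. Assign to each $\tau\in\Sigma_\alpha$ the pair $(1_{T^n},\tau)$ of elements of $P$. Add one new generator for every pair of elements of equal sort. This defines $U_{\alpha+1}$ and $\Sigma_{\alpha+1}$. An old generator acts on $P$ by left composition, so its action on $U_\alpha$ is unchanged.

Inserting the finitely many intermediate categories at each stage gives a continuous chain with tame steps. Lemma 9 applies to this *refined chain*, and cores are preserved at its limits.

At a limit $\delta\le\kappa$, the implication $pf=pf'\Rightarrow f=f'$ passes to $U_\delta$. Moreover, $U_\delta$ is the increasing union of the sets ${\downarrow}t^n_\alpha$, each isomorphic to some $\mathcal C_\delta/X$. So $U_\delta$ is a structure. These identifications also show that order and meets in each $U_\alpha$ are preserved at all later stages.

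Put $\mathcal C=\mathcal C_\kappa$, $U=U_\kappa$ and $G=\Gamma_\kappa$. Give each element of $U$ the rank of its sort. Then $|U|=\kappa$. By Step 4, $G$ is transitive on the elements of each sort.

### 5.5. Verification

**(G1) and (G2).** A small subset of $U$ lies in some $U_\alpha$, so it is bounded. If $gu=u$, then $g(uf)=uf$ for every $f$. Cores in $U$ come from cores in $\mathcal C$. For $u\in U_\alpha$, the element $v=t^i_\alpha$ witnesses the last assertion of (G2).

**(G3).** Let $F$ be a filter and choose $t\in F$. Identify ${\downarrow}t$ with $\mathcal C/X$, where $X$ is the sort of $t$. Lemma 9(2) gives a small base of $F\cap{\downarrow}t$, and hence of $F$. This applies equally in the forcing extensions specified.

For the index, choose $\alpha$ such that $\mathcal C_\alpha/X$ contains a base of $F$. Suppose $gF=F$. There are $x,y\in F\cap{\downarrow}t$ with $gx=y$; for instance, take $x=t\wedge g^{-1}t$. Such $x$ and $y$ are parallel arrows. Choose such a pair in the earliest possible category of the refined chain. We claim that it lies in $\mathcal C_\alpha$.

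Otherwise it first appears at a tame step $\mathcal C'\subseteq\mathcal C''$ with $\mathcal C_\alpha\subseteq\mathcal C'$. Choose $x',y'\in F\cap\mathcal C_\alpha$ below $x,y$ respectively. Write $x'=xu$ and $y'=yv$ in $\mathcal C''$. By (T1), $u,v\in\mathcal C'$. Let $w$ be their meet in $\mathcal C'$.

Then $xw$ and $yw$ lie in $\mathcal C'$, since they are composites of $x'$ and $y'$ with arrows of $\mathcal C'$. Also $xv=g^{-1}y'\in F$, so $xw=xu\wedge xv\in F$. As $g(xw)=yw$, this contradicts minimality and proves the claim.

If $g$ and $g'$ have the same pair $(x,y)$, then $g^{-1}g'\in G_x\subseteq G_F$. Since $\mathcal C_\alpha$ is small, so is the index.

**(G4).** Choose $t\in F$ above $Z$, and identify ${\downarrow}t$ with $\mathcal C/C$. Write $a=b\hat b$. The arrow $\hat b$ is non-invertible because $a<b$. By (G3) and the definition of rank, $F$ has a small base below $t$ consisting of elements of rank at most $i$. This base, together with $a,a',\hat b$, forms an insertion task.

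Consider a stage that treats this task and at which all arrows representing members of $Z$ are already old. Let $\mathcal D$ and $j$ be produced by Lemma 11 at that stage. As an element of ${\downarrow}t$, the arrow $j$ has the same sort as $b$. Choose $g$ with $gb=j$. Then $ga=j\hat b=a$. The first and third clauses of (G4) follow from Lemma 11(1) and (2).

For the second clause, let $z\in{\uparrow}a'\setminus F$. Replacing $z$ by $z\wedge t$, we may assume $z\le t$. If $z\in\mathcal D$, use Lemma 11(3). Otherwise let $(r,s)$ be its pair over $\mathcal D$, given by Lemma 9(1). Then $a'\le r<s$ and $r\notin F$. By Lemma 11(2), $a'\not\le j$, so $s\not\le j$. Therefore $j\wedge z\le j\wedge r\le a$, again by Lemma 11(3).

**(G5).** Write $a=e\hat a$ and $b=e\hat b$, and consider a stage treating the zigzag task $(e,ge,\hat a,\hat b)$. Take $t,e_1,e_2,e_3$ from that stage, and choose $g_k$ with $g_ke=e_k$ for $k=1,2,3$. The gluing equations give the four required equalities.

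The relations (7) persist in $U$. Let $x,y\le e$. By the first line of (7):

- if $g_1x\le t$, then $x\le a$ and $g_1x=x$;
- if $g_2x\le t$, then $x\le a\wedge b$ and $g_2x=x$;
- if $g_3x\le t$, then $x\le b$ and $g_3x=gx$.

Finally, suppose $g_kx=g_ly\not\le t$. The case $k=l$ is trivial, so let $k<l$. Since $e$, $ge$ and $e_1\wedge e_3$ are below $t$, the pair $(k,l)$ is $(1,2)$ or $(2,3)$. In the first case (7) gives $x,y\le b$, and $g_1,g_2$ agree on ${\downarrow}b$. In the second it gives $x,y\le a$, and $g_2,g_3$ agree on ${\downarrow}a$. In either case $x=y$.

This proves Proposition 3 and completes the proof of Theorem 1. ∎
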